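\documentclass{article}

\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[small]{titlesec}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ddt}{\frac{\partial}{\partial t}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\begin{document}

\centerline{\bf \large Interior derivative estimates for the Ricci flow}
\centerline{\bf \large from the injectivity radius}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that, in every dimension, a lower bound on the injectivity radius at a single time bounds the curvature of a Ricci flow and all of its derivatives. We deduce a purely local estimate in terms of the conjugate radius. The same method gives interior estimates for the K\"ahler-Ricci flow from bounds on the metric at a single time.
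\end{abstract}

\section{Introduction}

Let $M$ be a connected manifold of real dimension $n\ge 2$, and let $g(t)$, for $t\in[0,T]$, be a smooth solution of the Ricci flow
\begin{equation} \label{rf}
\ddt g = -2\Ric(g).
\end{equation}
We call the solution \emph{admissible} if it is complete with bounded curvature on $M\times[0,T]$. This is automatic when $M$ is closed, and the size of the bound will play no role. Write $B_t(x,r)$ for the geodesic balls of $g(t)$. We prove the following.

\begin{theorem} \label{main}
Let $g(t)$ be an admissible solution of (\ref{rf}). Let $x\in M$ and $0<r\le\sqrt{T}$, and suppose that
\begin{equation} \label{assume}
\inj_{g(T)} \ge r \quad \textrm{on } B_T(x,r).
\end{equation}
Then for each $k=0,1,2,\ldots$,
\[
|\nabla^k \Rm| \le \frac{C_k}{r^{k+2}} \quad \textrm{on } B_T(x,r/2)\times[T-cr^2,T],
\]
where $c>0$ depends only on $n$, and $C_k$ only on $n$ and $k$.
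\end{theorem}

Thus every Ricci flow on a closed manifold satisfies
\[
\max_M |\Rm|(\cdot,t) \le C(n)\left(\frac1t+\frac{1}{\inj(M,g(t))^2}\right).
\]
If the hypothesis is made at all times then it is enough to exclude conjugate points. The estimate then needs neither completeness nor any noncollapsing.

\begin{theorem} \label{local}
Let $g(t)$ be any smooth solution of (\ref{rf}), and let $p\in M$ and $r>0$. Suppose that for each $t\in[0,T]$ the ball $B_t(p,r)$ is relatively compact, and that no $g(t)$-geodesic of length at most $r$ in this ball contains a pair of conjugate points. Then for $t\in(0,T]$ and $k=0,1,2,\ldots$,
\[
|\nabla^k \Rm|^2 \le C(n,k)\left(\frac1t+\frac1{r^2}\right)^{k+2} \quad \textrm{on } B_t(p,r/2).
\]
\end{theorem}

As a consequence, both the occurrence and the rate of a singularity can be read off from the geodesics.

\begin{corollary} \label{cor}
\begin{enumerate}
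\item[(i)] Let $g(t)$ be a Ricci flow on a closed manifold with first singular time $T<\infty$. Then for $t$ close to $T$,
\[
c\le \inj(M,g(t))^2\max_M|\Rm|(\cdot,t)\le C(n),
\]
with $c>0$ depending only on $g(0)$ and $T$. In particular $\inj(M,g(t))\le C(n)\sqrt{T-t}$, and the singularity is of Type I if and only if $\inj(M,g(t))/\sqrt{T-t}$ is bounded away from zero.
\item[(ii)] A complete ancient Ricci flow whose time slices have no conjugate points is flat. If its curvature is bounded on compact time intervals, and we only assume that one slice $g(t_0)$ has no conjugate points, then it is flat for $t\le t_0$.
\end{enumerate}
\end{corollary}

Our starting point is the theorem of Sherman-Weinkove \cite{SW} that, for the K\"ahler-Ricci flow, a two-sided bound for the metric on a space-time cylinder controls all of its derivatives. Lott-Zhang \cite[Appendix A]{LZ} proved a related estimate and raised the question of a non-K\"ahler analogue. The statement of \cite{SW} does not carry over literally, since the non-flat asymptotically conical Ricci-flat metric on $\mathbb{R}^8$ found by Chi \cite{Chi} is uniformly equivalent to the Euclidean one. Theorems \ref{main} and \ref{local} provide a substitute which is valid for all Ricci flows. In the K\"ahler case our method shows that, for admissible solutions, the hypothesis of \cite{SW} is needed at one time only.

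\begin{theorem} \label{kahler}
Let $g(t)$ be an admissible K\"ahler solution of (\ref{rf}), with $n=2m$. Suppose that an open subset of $M$ is biholomorphic to the Euclidean ball $B_r\subset\mathbb{C}^m$, where $r\le\sqrt T$, and that
\[
\frac1N \hat g\le g(T)\le N\hat g \quad\textrm{on } B_r,
\]
for $\hat g$ the Euclidean metric. Then $|\nabla^k\Rm|\le C(n,N,k)\,r^{-k-2}$ on $B_{r/2}\times[T-c(n,N)r^2,T]$, for each $k=0,1,2,\ldots$.
\end{theorem}

For Einstein metrics, Theorem \ref{main} is due to Anderson \cite{A}, whose proof uses the Cheeger-Gromoll splitting theorem. The earlier estimates of this kind for the flow that we know of in general dimensions, such as those of Dai-Wei-Ye \cite{DWY} and Chen \cite{Che}, assume a bound on the Ricci curvature in addition to one on the conjugate or injectivity radius. Bamler's backward pseudolocality theorem \cite{B3} has the same conclusion as Theorem \ref{main}, but assumes bounds on the full curvature tensor and the volume at time $T$. See also Wang-Zhang \cite{WZ} for an $\varepsilon$-regularity theorem involving volume ratios.

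Without a Ricci bound the splitting theorem is not available. We use instead the idea of Hopf \cite{Ho} and Green \cite{G1, G2} of averaging over the geodesic flow (compare also \cite{GMT}), together with Bamler's theory \cite{B1,B2,B3}. We first show that, under (\ref{assume}), the scalar curvature controls the full curvature. The Hopf-Green inequality then gives a scale-invariant integral bound, which forces the singular set of any limit of time slices to have zero capacity. At a suitable scale the regular part of such a limit is conical, and a second application of the inequality shows that its scalar curvature vanishes. Since we argue by contradiction, our constants, unlike those of \cite{SW}, are not explicit.

Section \ref{secheat} lists the results that we quote. Theorem \ref{main} is proved in Sections \ref{secstatic}, \ref{secint} and \ref{secpoint}. Theorems \ref{local} and \ref{kahler} are proved in Sections \ref{seclocal} and \ref{seckahler}, and Corollary \ref{cor} in Section \ref{seccor}. The letters $C$ and $c$ denote positive uniform constants whose values may change.

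\section{Bounds on the heat kernel} \label{secheat}

In Sections \ref{secheat}--\ref{secpoint} our flows are admissible and defined for $t\in[-A^2,0]$, and we put $\tau=-t$. Distances $d$, balls $B(x,s)$ and volumes $|\cdot|$ refer to $g(0)$ unless a time is indicated. By the maximum principle, the scalar curvature satisfies
\begin{equation} \label{Rlower}
R\ge -n/A^2 \quad\textrm{for } \tau\le A^2/2.
\end{equation}
Define the curvature radius
\[
\rho(x)=\sup\{s\in(0,A] : |\Rm|\le s^{-2} \textrm{ on } B(x,s)\times[-s^2,0]\}.
\]
It is a positive $1$-Lipschitz function on $(M,g(0))$.

Let $K(x;\cdot,\tau)=(4\pi\tau)^{-n/2}e^{-f}$ be the conjugate heat kernel based at $(x,0)$, so that $\partial_\tau K=\Delta K-RK$. Write $\nu_{x,\tau}=K\,dV_{g(-\tau)}$ for the corresponding probability measure and $\NN_x(\tau)=\int f\,d\nu_{x,\tau}-n/2$ for the Nash entropy. Let $D_\tau(x,y)$ be the $1$-Wasserstein distance between $\nu_{x,\tau}$ and $\nu_{y,\tau}$ with respect to $g(-\tau)$.

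We need the following results from \cite{B1}, valid for $\tau\le A^2/4$ with constants depending only on $n$. The papers \cite{B1,B2,B3} are written for closed manifolds. For their extension to admissible flows see the appendix of \cite{B4}, and also \cite{FL}.

\begin{enumerate}
\item[(H1)] (Proposition 5.2.) $\NN_x(\tau)$ is nonpositive and nonincreasing, and
\[
\frac{d^2}{d\tau^2}\big(\tau\NN_x(\tau)\big)=-2\tau\int\Big|\Ric+\nabla^2f-\frac{g}{2\tau}\Big|^2d\nu_{x,\tau}.
\]
\item[(H2)] (Lemma 2.7, Theorems 8.1 and 9.8.) $D_\tau(x,y)$ is nonincreasing in $\tau$ and at most $d(x,y)$. Moreover
\[
|B(x,\sqrt\tau)|\le|\{y: D_\tau(x,y)<\sqrt\tau\}|\le Ce^{\NN_x(\tau)}\tau^{n/2}.
\]
\item[(H3)] (Proposition 3.12, Theorem 7.2.) There is a point $z$, called a center of $\nu_{x,\tau}$, with $\int d_{g(-\tau)}(z,\cdot)\,d\nu_{x,\tau}\le C\sqrt\tau$ and
\[
K(x;y,\tau)\le C\tau^{-n/2}\exp\Big(-\NN_x(\tau)-\frac{d^2_{g(-\tau)}(z,y)}{9\tau}\Big).
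\]
\item[(H4)] (Theorem 4.1.) If $\nu_{x,\tau}(E)\ge a>0$ and $d(x,y)\le L\sqrt\tau$, then $\nu_{y,\tau}(E)\ge c(a,L)>0$.
\item[(H5)] (Theorem 10.2.) There is $\varepsilon>0$ such that $\NN_x(\tau)\ge-\varepsilon$ implies $\rho(x)\ge\varepsilon\sqrt\tau$.
\end{enumerate}

We also use Perelman's lower bound \cite[Corollary 9.5]{P}: for any path $\gamma:[0,\tau]\to M$ from $x$ to $y$,
\begin{equation} \label{ell}
K(x;y,\tau)\ge(4\pi\tau)^{-n/2}\exp\Big(-\frac1{2\sqrt\tau}\int_0^\tau\sqrt s\,\big(R+|\gamma'|^2\big)_{g(-s)}\,ds\Big).
\end{equation}
In particular
\begin{equation} \label{near}
K(x;\cdot,\tau)\ge c\tau^{-n/2} \quad\textrm{on } B(x,\sqrt\tau), \quad\textrm{if } \tau\le\rho(x)^2.
\end{equation}

A sequence of pointed admissible flows $(M_i,g_i(t),x_i)$, $t\in[-A_i^2,0]$, will be called \emph{noncollapsed} if $A_i\to\infty$ and there is $\kappa>0$ such that
\begin{equation} \label{nc}
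|B(y,s)|\ge\kappa s^n \quad\textrm{for } y\in B(x_i,A_i/2) \textrm{ and } s\le A_i/4.
\end{equation}
By (H2) there is then a constant $Y=Y(n,\kappa)$ with
\begin{equation} \label{Y}
-Y\le\NN_y(\tau)\le0 \quad\textrm{for } y\in B(x_i,A_i/2) \textrm{ and } \tau\le A_i^2/16.
\end{equation}
If $\inj_{g_i(0)}\ge A_i$ on $B(x_i,A_i)$ then (\ref{nc}) holds with $\kappa=\kappa(n)$, by Croke's inequality \cite[Theorem 11 and Proposition 14]{Cr}.

Finally we quote Bamler's description of static limits (see \cite{B2} and \cite[Theorems 2.4, 2.5 and 2.16]{B3}).

\begin{enumerate}
\item[(H6)] Suppose that along a noncollapsed sequence $\int_0^\tau\!\int|\Ric|^2d\nu_{x_i,s}\,ds\to0$ for every $\tau$. Then a subsequence has a limit of the following kind. There is a complete, locally compact length space $X$, which is the metric completion of a connected Ricci-flat $n$-manifold $(X_0,h)$. The set $S=X\setminus X_0$ has Minkowski dimension at most $n-4$. There are time-preserving embeddings of an exhaustion of $X_0\times(-\infty,0)$ into $M_i\times[-A_i^2,0)$, under which $g_i$, $\partial_t$ and $K(x_i;\cdot,\cdot)$ converge smoothly to $h$, $\partial_t$ and a function with integral $1$ on each time slice.
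\end{enumerate}

Applying (H2) with final time $-1$ shows that balls of radius $s$ in $X$ have volume at most $Cs^n$. Hence for every bounded set $E\subset X_0$,
\begin{equation} \label{tube}
\mathrm{Vol}_h\{p\in E: d(p,S)\le s\}\le C(E)s^3 \quad\textrm{for } 0<s\le 1.
\end{equation}
It follows that \emph{almost every geodesic of $X_0$ is defined for all time}. Indeed, let $U\subset X_0$ be compact, and let $\mathcal B$ be the set of unit vectors over $U$ whose geodesics reach $S$ before time $L$. For small $s$, each of these geodesics spends time at least $s$ within distance $s$ of $S$. The geodesic flow preserves the Liouville measure $\mu$, so (\ref{tube}) gives $s\,\mu(\mathcal B)\le C(U,L)s^3$. Therefore $\mu(\mathcal B)=0$.

\section{Ricci-flat limits} \label{secstatic}

The limit in (H6) concerns negative times, while our hypotheses concern time $0$. In this section we connect the two.

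\begin{proposition} \label{static}
Let $(M_i,g_i(t),x_i)$ be a noncollapsed sequence with $\limsup R(x_i,0)\le0$. After passing to a subsequence, there are a space $X\supset X_0$ as in (H6) and embeddings $\psi_i$ of an exhaustion of $X_0$ into $M_i$, such that:
\begin{enumerate}
\item[(a)] $\psi_i^*g_i(t)\to h$ smoothly on compact subsets of $X_0\times(-\infty,0]$.
\item[(b)] $d(x_i,\psi_i(p))$ is bounded for each $p\in X_0$.
\item[(c)] If $h$ is flat and $\exp_p$ is injective on its domain for every $p\in X_0$, then $\rho(x_i)\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
From $(\partial_t-\Delta)R=2|\Ric|^2$ and (\ref{Rlower}),
\[
2\int_0^\tau\!\!\int|\Ric|^2d\nu_{x_i,s}\,ds=R(x_i,0)-\int R\,d\nu_{x_i,\tau}\le o(1).
\]
So (H6) applies. Let $\psi_i$ be the embeddings that it gives at time $-1$. Since the vector fields $\partial_t$ converge, (a) holds on compact subsets of $X_0\times(-\infty,0)$.

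Fix $p\in X_0$. Choose $s$ so small that $B_h(p,2s)$ is relatively compact in $X_0$ and almost Euclidean at scale $s$. We apply the pseudolocality theorem (\cite[Theorem 10.3]{P}, \cite{Lu}) to $g_i$, starting at time $-\delta s^2$ for a small $\delta=\delta(n)$. It bounds the curvature near $\psi_i(p)$ up to time $0$, uniformly in $i$. By Shi's estimates \cite{Shi}, the flows $\psi_i^*g_i(t)$ are bounded in every $C^k$ near $(p,0)$. Any limit equals $h$ for $t<0$, and hence for $t=0$. This proves (a).

For (b), put $B_i=B(x_i,1)$. Since $X_0$ is connected, it suffices to find a compact $U\subset X_0$ such that $\psi_i(U)$ meets $B_i$ for infinitely many $i$. Suppose there is none, and consider
\[
v_i(\cdot,\tau)=\int_{B_i}K(y;\cdot,\tau)\,dV_{g_i(0)}(y), \qquad 0<\tau\le1.
\]
This solves the conjugate heat equation, starting from the characteristic function of $B_i$. Its integral is $|B_i|\le C$, and $0\le v_i\le2$ for large $i$ by (\ref{Rlower}). By (a) and local parabolic estimates, a subsequence of $\psi_i^*v_i$ converges smoothly on compact subsets of $X_0\times[0,1]$. The limit $v$ satisfies
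\[
\partial_\tau v=\Delta_hv, \qquad v(\cdot,0)=0, \qquad 0\le v\le2, \qquad \int_{X_0} v\le C.
\]
Here and below, let $\eta$ be the continuous function which is $0$ on $(-\infty,1]$, linear on $[1,2]$ and $1$ on $[2,\infty)$. The function $\chi=\eta(d(\cdot,S)/s)\,(1-\eta(d(\cdot,p)/L))$ has compact support in $X_0$. By (\ref{tube}),
\[
\frac{d}{d\tau}\int\chi^2v^2\le2\int|\nabla\chi|^2v^2\le C(L)s+\frac{C}{L^2}.
\]
Letting $s\to0$ and then $L\to\infty$ gives $v\equiv0$.

On the other hand, (H6) gives a compact $U$ with $\nu_{x_i,1}(\psi_i(U))\ge1/2$ for large $i$. By (H4), $\nu_{y,1}(\psi_i(U))\ge c$ for all $y\in B_i$. Hence $\int_Uv(\cdot,1)\ge c\kappa$. This contradiction proves (b).

For (c), choose $p\in X_0$ such that almost every geodesic from $p$ is defined for all time. The domain $\mathcal D$ of $\exp_p$ is then an open star-shaped subset of $\mathbb{R}^n$ of full measure, and $\exp_p$ is an injective local isometry. Fix $\tau>0$, and put $p_i=\psi_i(p)$ and
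\[
k_i(\xi)=K(p_i;\psi_i(\exp_p\xi),\tau), \qquad \Gamma(\xi)=(4\pi\tau)^{-n/2}e^{-|\xi|^2/4\tau}.
\]
Apply (\ref{ell}) to the paths $s\mapsto\psi_i(\exp_p(\sqrt{s/\tau}\,\xi))$. By (a) we get $k_i\ge\Gamma-o(1)$ on each compact set $E\subset\mathcal D$. Since $\nu_{p_i,\tau}$ has mass $1$ and $\int_{\mathcal D}\Gamma=1$, it follows that $k_i\to\Gamma$ in $L^1(E)$.

By (b), (\ref{Y}) and (H3), the potential $f$ of $\nu_{p_i,\tau}$ satisfies $f\ge-C$ on all of $M_i$. In particular $k_i$ is bounded above, and
\[
\liminf_{i\to\infty}\NN_{p_i}(\tau)\ge\int_E\frac{|\xi|^2}{4\tau}\,\Gamma-C\Big(1-\int_E\Gamma\Big)-\frac n2.
\]
The right side tends to $0$ as $E$ exhausts $\mathcal D$. Thus $\NN_{p_i}(\tau)\to0$ for every $\tau$, and $\rho(p_i)\to\infty$ by (H5). Since $\rho$ is $1$-Lipschitz, (b) gives $\rho(x_i)\to\infty$.
\end{proof}

\section{Integral bound on curvature} \label{secint}

Throughout this section we assume that
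\begin{equation} \label{inj}
\inj_{g(0)}\ge A \quad\textrm{on } B(x,A).
\end{equation}
We begin by bounding the full curvature in terms of $R_+=\max(R(\cdot,0),0)$.

\begin{proposition} \label{scalar}
There is a constant $C=C(n)$ such that $\rho^{-2}\le C(R_++A^{-2})$ on $B(x,A/2)$.
\end{proposition}

\begin{proof}
Replacing $A$ by $A/2$, it is enough to prove this at $x$. If it fails, then after rescaling there is a sequence satisfying (\ref{inj}) with $\rho(x_i)=1$, $R_+(x_i)\to0$ and $A_i\to\infty$. We apply Proposition \ref{static}, and obtain a contradiction by checking the hypotheses of part (c).

By (a) and (b), every geodesic segment in $X_0$ is a limit of $g_i(0)$-geodesics which have bounded length and lie at bounded distance from $x_i$. These are minimizing for large $i$. Any competing path in $X_0$ can be transplanted to $M_i$ by $\psi_i$. Hence every geodesic segment in $X_0$ is minimizing. Since segments can always be slightly prolonged, two distinct geodesics from $p$ cannot meet again. So $\exp_p$ is injective.

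Let $\gamma:\mathbb{R}\to X_0$ be a complete unit speed geodesic, with parallel orthonormal normal fields $e_1,\ldots,e_{n-1}$. Its index form $I$ is nonnegative on compactly supported fields. With $\lambda(s)=1-\eta(|s|/L)$ we have, since $h$ is Ricci-flat,
\[
\sum_jI(\lambda e_j,\lambda e_j)=(n-1)\int(\lambda')^2\to0 \quad\textrm{as } L\to\infty.
\]
By the Cauchy-Schwarz inequality, $I(\lambda e_j,W)\to0$ for every compactly supported field $W$. But for large $L$ this quantity equals $-\int\langle\Rm(e_j,\gamma')\gamma',W\rangle$. Hence $\Rm(\cdot,\gamma')\gamma'=0$. Almost every geodesic is complete, so $h$ is flat.
\end{proof}

Next we recall the Hopf-Green inequality, in a localized form. Let $\GG$ be the geodesic vector field on the unit tangent bundle $SM$ of $g(0)$. Normalize the Liouville measure $\mu$ so that the fibers have mass $1$. If $\varphi$ is a Lipschitz function on $SM$ with compact support over $B=B(x,A/4)$, then
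\begin{equation} \label{hopf}
\int_{SM}\Ric(v,v)\,\varphi^2\,d\mu\le(n-1)\int_{SM}(\GG\varphi)^2\,d\mu.
\end{equation}
Indeed, by (\ref{inj}) each maximal geodesic segment in $B$ has length at most $A/2$ and is minimizing, and $\varphi$ vanishes near its ends. Summing the inequalities $I(\varphi e_j,\varphi e_j)\ge0$ shows that $(n-1)(\GG\varphi)^2-\Ric(v,v)\varphi^2$ has nonnegative average over each such segment. Since $\mu$ is invariant under the geodesic flow, replacing a function by these averages does not change its integral. This gives (\ref{hopf}).

When $\varphi$ is a function on $M$, (\ref{hopf}) reads $\int R\varphi^2\le(n-1)\int|\nabla\varphi|^2$. Take $\varphi=1-\eta(d(x,\cdot)/L)$. Using (\ref{Rlower}), (H2) and Proposition \ref{scalar}, we obtain
\begin{equation} \label{energy}
\int_{B(x,L)}\rho^{-2}\,dV_{g(0)}\le CL^{n-2} \quad\textrm{for } L\le A/10.
\end{equation}
For general noncollapsed flows, Fang-Li \cite{FL} proved such a bound for $\rho^{-2+\varepsilon}$. We will need the exponent $-2$ exactly.

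\section{Pointwise bound on curvature} \label{secpoint}

We now prove Theorem \ref{main}. It suffices to show that (\ref{inj}) implies
\begin{equation} \label{goal}
\rho(x)\ge c(n)A.
\end{equation}
The theorem follows by applying (\ref{goal}) with $A=r/2$ at each point of $B_T(x,r/2)$, and then using Shi's estimates.

Suppose that (\ref{goal}) is false. Then there is a sequence satisfying (\ref{inj}) with $\rho(x_i)=1$ and $A_i\to\infty$. Choose integers $l=l_i\to\infty$ with $l^{2l}\le A_i^2/16$. By (\ref{Y}), the monotone function $\NN_{x_i}$ oscillates by at most $Y/l$ on one of the intervals $[l^{2j},l^{2j+2}]$, $0\le j<l$. Rescale so that this interval becomes $[1/l,l]$, and pass to a subsequence. We still have (\ref{inj}) with $A_i\to\infty$, and now
\begin{equation} \label{const}
\rho(x_i)\le1, \qquad \NN_{x_i}\to\textrm{constant, locally uniformly on } (0,\infty).
\end{equation}

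\medskip\noindent
{\it Step 1. The limit.} By (\ref{nc}) and (H2), a subsequence of $(M_i,g_i(0),x_i)$ converges in the pointed Gromov-Hausdorff sense to a proper metric space $Z$. We may assume that the curvature radii converge to a $1$-Lipschitz function $\rho:Z\to[0,\infty)$. The open set $\Omega=\{\rho>0\}$ is nonempty by (\ref{nc}) and (\ref{energy}).

By Shi's estimates and (\ref{inj}), the convergence is smooth on $\Omega$, which is a manifold, possibly incomplete and disconnected. The flows converge smoothly to a Ricci flow $g$ on
\[
\mathcal P=\{(y,-\tau): y\in\Omega,\ 0\le\tau<\rho(y)^2/4\}.
\]
It has $R\ge0$. By (\ref{energy}),
\begin{equation} \label{finite}
\int_{E}\rho^{-2}<\infty \quad\textrm{for every set } E\subset\Omega \textrm{ which is bounded in } Z.
\end{equation}
For $y\in\Omega$ we write $y_i\in M_i$ for the corresponding points converging to $y$.

By (H3) and parabolic estimates, we may assume that $K(x_i;\cdot,\cdot)$ converges smoothly on $\mathcal P\cap\{\tau>0\}$ to a solution $K\ge0$ of the conjugate heat equation. This solution is positive. Indeed, for $y\in\Omega$ and small $s$, (\ref{near}) and (\ref{nc}) give $\nu_{y_i,s}(B(y_i,\sqrt s))\ge c$. By (H4), $K(\cdot,s)$ does not vanish identically on $B(y,\sqrt s)$. As $s$ is arbitrarily small, the strong maximum principle gives $K>0$.

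\medskip\noindent
{\it Step 2. The final slice is conical.} Write $K=(4\pi\tau)^{-n/2}e^{-f}$. By (\ref{const}), the concave functions $\tau\NN_{x_i}(\tau)$ converge to a linear function. So their second derivatives tend to zero in $L^1_{\mathrm{loc}}$, and (H1) gives
\begin{equation} \label{soliton}
\Ric+\nabla^2f=\frac{g}{2\tau} \quad\textrm{on } \mathcal P\cap\{\tau>0\}.
\end{equation}
The computation which follows is familiar for smooth shrinking solitons (cf.\ \cite{KW}). By (\ref{soliton}) and the Bianchi identity, the function
\[
w=\tau(2\Delta f-|\nabla f|^2+R)+f-n=f-\tau(|\nabla f|^2+R)
\]
has zero gradient. By \cite[Proposition 9.1]{P} and (\ref{soliton}), $wK$ solves the conjugate heat equation. So $w$ is locally constant in space-time. Also $\partial_\tau f=\Delta f-|\nabla f|^2+R-n/2\tau=-|\nabla f|^2$. Hence $F=\tau f$ satisfies
\[
\partial_\tau F=w+\tau R, \qquad F-|\nabla F|^2=\tau(w+\tau R), \qquad \nabla^2F=\frac g2-\tau\Ric.
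\]
The first equation shows that $F$ extends smoothly to $\tau=0$. On $(\Omega,g(0))$ define $V=2\nabla F$ and $b=|V|$. The other two equations give
\begin{equation} \label{cone}
b=2\sqrt F, \qquad \nabla V=\mathrm{Id}.
\end{equation}
In particular $\Ric(V,\cdot)=0$, the zeros of $V$ are isolated, and $|\nabla b|=1$ away from them.

\medskip\noindent
{\it Step 3. The sublevel sets of $b$.} We claim that for $L\ge1$ the set $\Omega_L=\{y\in\Omega: b(y)\le L\}$ is bounded in $Z$, and that
\begin{equation} \label{vol}
|\Omega_L|\le CL^n.
\end{equation}
Let $y\in\Omega$ and let $\tau<\min(1,\rho(y)^2/4)$. Let $z_i$ and $z_i'$ be centers of $\nu_{x_i,\tau}$ and $\nu_{y_i,\tau}$. By (H3), (\ref{Y}) and (\ref{near}),
\[
\limsup_{i\to\infty} d^2_{g_i(-\tau)}(z_i,y_i)\le9F(y,\tau)+C\tau, \qquad d^2_{g_i(-\tau)}(z_i',y_i)\le C\tau.
\]
Therefore
\[
\limsup_{i\to\infty} D_1(x_i,y_i)\le\limsup_{i\to\infty} D_\tau(x_i,y_i)\le\big(9F(y,\tau)+C\tau\big)^{1/2}+C\sqrt\tau.
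\]
Letting $\tau\to0$, we see that the left side is at most $\frac32b(y)$.

Now let $y^1,\ldots,y^q\in\Omega_L$ have mutual distances at least $3L$ in $Z$. For large $i$ the balls $B(y^j_i,L)$ are disjoint and lie in $\{D_{9L^2}(x_i,\cdot)<3L\}$. Comparing (\ref{nc}) with (H2) gives $q\le C$. So $\Omega_L$ is covered by at most $C$ balls of radius $3L$, and the claim follows from (H2).

\medskip\noindent
{\it Step 4. The scalar curvature vanishes.} By smooth convergence, (\ref{hopf}) holds for compactly supported Lipschitz functions on $S\Omega$. Define
\[
u(y,v)=\max\big(1-|V|^2+\langle V,v\rangle^2,\ 0\big).
\]
By (\ref{cone}), $\GG|V|^2=2\langle V,v\rangle=\GG\langle V,v\rangle^2$. So $u$ is constant along geodesics. On an actual cone, it is supported on the geodesics which pass within distance $1$ of the vertex.

Fix $y$ with $b(y)>0$. The function $u(y,\cdot)$ is invariant under the orthogonal maps fixing $V$, and $\Ric(V,\cdot)=0$. Writing $v^\perp$ for the component of $v$ orthogonal to $V$, we get
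\[
\int_{S_y\Omega}u^2\,\Ric(v,v)\,dv=a(y)R(y), \qquad a(y)=\frac1{n-1}\int_{S_y\Omega}u^2|v^\perp|^2dv>0.
\]
Moreover $0\le u\le1$, and $u$ vanishes unless $|v^\perp|\le1/b$. Thus
\[
\int_{S_y\Omega}u^2\,dv\le\min(1,Cb^{1-n}).
\]

Put $\chi=\eta(\rho/s)\,(1-\eta(b/L))$. By Step 3, $\chi$ has compact support in $\Omega$. We apply (\ref{hopf}) to $\varphi=\chi u$, for which $|\GG\varphi|\le u|\nabla\chi|$. This gives
\[
\int_\Omega aR\chi^2\le C\int_{\Omega_{2L}\cap\{s\le\rho\le2s\}}\rho^{-2}+CL^{-2}L^{1-n}|\Omega_{2L}|.
\]
As $s\to0$ the first term on the right tends to zero, by (\ref{finite}). The second is at most $C/L$, by (\ref{vol}). Since $R\ge0$ we obtain $\int_{\Omega_L}aR\le C/L$. Letting $L\to\infty$ shows that $R(\cdot,0)\equiv0$ on $\Omega$.

Now take any $y\in\Omega$. Then $R(y_i,0)\to0$, so Proposition \ref{scalar} gives $\rho(y_i)\to\infty$. This is impossible, because $\rho(y_i)\le1+d(x_i,y_i)$. Hence (\ref{goal}) holds, and Theorem \ref{main} is proved.

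\section{Local estimates} \label{seclocal}

In this section we prove Theorem \ref{local}, by a point selection argument in the style of \cite[Section 10]{P}. Put
\[
\sigma(x,t)=\min\big(\sqrt t,\ 3r/4-d_{g(t)}(p,x)\big).
\]
The set $\{\sigma\ge0\}$ is compact. Let $\Lambda$ be the smallest number with $\Lambda\ge8$ and $\sigma^2|\Rm|\le\Lambda^2$ on this set. We claim that there is $\delta=\delta(n)\in(0,1)$ such that, whenever $\sigma_0=\sigma(x_0,t_0)>0$,
\begin{equation} \label{cyl}
|\Rm|\le4\Lambda^2/\sigma_0^2 \quad\textrm{on } B_{t_0}(x_0,\sigma_0/8)\times[t_0-\delta\sigma_0^2/\Lambda,\,t_0].
\end{equation}
It is enough to show that $\sigma\ge\sigma_0/2$ on this cylinder. Clearly $\sqrt t\ge\sigma_0/2$ there. For $x$ in the ball we have $d_{g(t_0)}(p,x)\le3r/4-7\sigma_0/8$. As long as $d_{g(t)}(p,x)\le3r/4-5\sigma_0/8$, the $g(t)$-balls of radius $\sigma_0/\Lambda$ about $p$ and $x$ lie in $\{\sigma\ge\sigma_0/2\}$. Then \cite[Lemma 8.3(b)]{P} gives $\partial_td_{g(t)}(p,x)\ge-C\Lambda/\sigma_0$. So the distance increases by at most $C\delta\sigma_0$ as we go back in time through the cylinder. Choosing $C\delta\le1/8$ proves the claim.

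By (\ref{cyl}) and Shi's estimates, it remains to show that $\Lambda\le C(n)$. Suppose instead that $\Lambda_i\to\infty$ for a sequence of flows, and let $(x_i,t_i)$ be points where $\sigma^2|\Rm|=\Lambda_i^2$. Translate time and rescale so that $t_i=0$ and $|\Rm|(x_i,0)=1$. Then $|\Rm|\le4$ on $B_0(x_i,\Lambda_i/8)\times[-\delta\Lambda_i,0]$. Also, the $g_i(0)$-geodesics of length at most $\Lambda_i$ in this ball have no conjugate points.

We may therefore pull back the flows, by the exponential map of $g_i(0)$ at $x_i$, to the ball of radius $\Lambda_i/8$ in $T_{x_i}M_i$. By the Gauss lemma, the injectivity radius of the pulled back metric $g_i(0)$ at the origin is $\Lambda_i/8$. Hamilton's compactness theorem \cite{Ha} gives a complete limit flow for $t\le0$, with $|\Rm|\le4$, whose final slice is not flat.

This slice has no conjugate points, because a geodesic segment on which the index form takes a negative value would persist for large $i$. By the Cartan-Hadamard theorem, its universal cover has infinite injectivity radius. Applying Theorem \ref{main} to the lifted flow and letting $r\to\infty$ shows that the slice is flat. This contradiction proves Theorem \ref{local}.

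\section{Estimates for the K\"ahler-Ricci flow} \label{seckahler}

We now prove Theorem \ref{kahler}. Translate time so that the final time is $0$, and define $\rho$ as in Section \ref{secheat} with $A=r$. Constants may now depend on $N$. We first establish the analogue of Proposition \ref{scalar}:
\begin{equation} \label{kscalar}
\rho^{-2}\le C(R_++r^{-2}) \quad\textrm{on } B_{3r/4}.
\end{equation}

If this fails then, after rescaling the metrics and the coordinates, there are points $x_i\in B_{3r_i/4}$ with $\rho(x_i)=1$, $R_+(x_i)\to0$ and $r_i\to\infty$. The sequence is noncollapsed with $A_i=r_i/(4\sqrt N)$, so Proposition \ref{static} applies. Center the coordinates at $x_i$. By (a) and (b), along a subsequence the complex structures converge on $X_0$, and the coordinates converge to a holomorphic map $\zeta:X_0\to\mathbb{C}^m$ with
\[
N^{-1}\zeta^*\hat g\le h\le N\zeta^*\hat g.
\]
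This map is injective, since $|\zeta(p)-\zeta(q)|\ge N^{-1/2}\liminf d(\psi_i(p),\psi_i(q))>0$ for $p\ne q$. It extends to a Lipschitz map on $X$, and $\zeta(S)$ has Hausdorff dimension at most $n-4$.

The closed set $E=\mathbb{C}^m\setminus\zeta(X_0)$ is contained in $\zeta(S)$. Indeed, let $q\in E$. Since $X$ is complete, any segment from a point of $\zeta(X_0)$ to $q$ first leaves $\zeta(X_0)$ at a point of $\zeta(S)$. If $q\notin\zeta(S)$, the radial projection of $\zeta(S)$ from $q$ would contain an open subset of the $(n-1)$-sphere, which is impossible. So $E$ has zero capacity, and is removable for bounded solutions and subsolutions of uniformly elliptic equations in divergence form.

We now follow the proof of Li-Li-Zhang \cite{LLZ} of the Liouville theorem for the complex Monge-Amp\`ere equation. Regard $h$ as a metric on $\mathbb{C}^m\setminus E$, and let $H=(h^{j\bar k})$ be its inverse. The function $\log\det H$ is bounded and pluriharmonic, and hence constant. For a constant covector $\xi$, the function $u=H(\xi,\bar\xi)$ is bounded and, by the Bochner formula, $h$-subharmonic. The weak Harnack inequality \cite[Theorem 8.18]{GT}, applied to $\sup u-u$, shows that the average of $u$ over $B_L$ tends to $\sup u$ as $L\to\infty$.

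So the averages of $H$ converge to a matrix $H_\infty\ge H$, and the averages of $|H_\infty-H|$ tend to zero. Thus $\det H_\infty=\det H$, which forces $H\equiv H_\infty$. Hence $h$ is flat and its exponential maps are injective. Part (c) of Proposition \ref{static} now contradicts $\rho(x_i)=1$, and (\ref{kscalar}) follows.

To finish, scale so that $r=1$ and fix $x\in B_{1/2}$. At the final time, $R=-\Delta\log\det(g_{j\bar k})$ and $|\log\det(g_{j\bar k})|\le C$. Let $G$ be the Dirichlet Green's function of $\Delta$ on $B_{3/4}$ with pole $x$. Green's formula gives $\int GR\,dV\le C$. By \cite{LSW}, we have $\int G\,dV\le C$, and $G(y)\ge c|y-x|^{2-n}$ for $|y-x|\le1/8$. By (\ref{kscalar}), (\ref{Rlower}) and the Lipschitz property of $\rho$,
\[
R(y)\ge c\,\big(\rho(x)+|y-x|\big)^{-2}-C.
\]
Combining these we find
\[
\int_0^{1/8}\frac{s\,ds}{(\rho(x)+s)^2}\le C.
\]
So $\rho(x)\ge c$, and Shi's estimates complete the proof of Theorem \ref{kahler}.

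\section{Proof of Corollary \ref{cor}} \label{seccor}

For (i), write $Q(t)=\max_M|\Rm|(\cdot,t)$ and $\iota(t)=\inj(M,g(t))$. Theorem \ref{main} gives $Q\min(\iota^2,t)\le C(n)$. The maximum principle applied to $|\Rm|^2$ gives the standard lower bound $Q\ge c(n)/(T-t)$. Hence for $t$ close to $T$ we have $\iota^2Q\le C(n)$, and so $\iota^2\le C(n)(T-t)$.

The reverse inequality $\iota^2Q\ge c$ follows from Perelman's noncollapsing theorem \cite[Section 4]{P} and the injectivity radius estimate of Cheeger-Gromov-Taylor \cite{CGT}. The singularity is of Type I precisely when $(T-t)Q$ is bounded, which gives the last assertion.

The first statement of (ii) follows from Theorem \ref{local}, by letting $r\to\infty$ and moving the initial time to $-\infty$. For the second, the universal cover of $(M,g(t_0))$ has infinite injectivity radius. We apply Theorem \ref{main} to the lifted flow with final time $t_0$, and let $r\to\infty$.

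\begin{thebibliography}{DWY}
\small

\bibitem[A]{A} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

\bibitem[B1]{B1} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[B2]{B2} R. Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. 233 (2023).

\bibitem[B3]{B3} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[B4]{B4} R. Bamler, \emph{On the fundamental group of non-collapsed ancient Ricci flows}, arXiv:2110.02254.

\bibitem[CGT]{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

\bibitem[Che]{Che} C.-W. Chen, \emph{Shi-type estimates of the Ricci flow based on Ricci curvature}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (2020).

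\bibitem[Chi]{Chi} H. Chi, \emph{Einstein metrics of cohomogeneity one with $S^{4m+3}$ as principal orbit}, Comm. Math. Phys. 386 (2021).

\bibitem[Cr]{Cr} C. Croke, \emph{Some isoperimetric inequalities and eigenvalue estimates}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\bibitem[DWY]{DWY} X. Dai, G. Wei and R. Ye, \emph{Smoothing Riemannian metrics with Ricci curvature bounds}, Manuscripta Math. 90 (1996).

\bibitem[FL]{FL} H. Fang and Y. Li, \emph{On the structure of noncollapsed Ricci flow limit spaces}, arXiv:2510.12398.

\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[G1]{G1} L. Green, \emph{A theorem of E. Hopf}, Michigan Math. J. 5 (1958).

\bibitem[G2]{G2} L. Green, \emph{Auf Wiedersehensfl\"achen}, Ann. of Math. 78 (1963).

\bibitem[GMT]{GMT} C. Guillarmou, M. Mazzucchelli and L. Tzou, \emph{Asymptotically Euclidean metrics without conjugate points are flat}, arXiv preprint, 2019.

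\bibitem[Ha]{Ha} R. Hamilton, \emph{A compactness property for solutions of the Ricci flow}, Amer. J. Math. 117 (1995).

\bibitem[Ho]{Ho} E. Hopf, \emph{Closed surfaces without conjugate points}, Proc. Nat. Acad. Sci. U.S.A. 34 (1948).

\bibitem[KW]{KW} B. Kotschwar and L. Wang, \emph{Rigidity of asymptotically conical shrinking gradient Ricci solitons}, J. Differential Geom. 100 (2015).

\bibitem[LLZ]{LLZ} C. Li, J. Li and X. Zhang, \emph{A mean value formula and a Liouville theorem for the complex Monge-Amp\`ere equation}, Int. Math. Res. Not. (2020).

\bibitem[LSW]{LSW} W. Littman, G. Stampacchia and H. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa 17 (1963).

\bibitem[LZ]{LZ} J. Lott and Z. Zhang, \emph{Ricci flow on quasiprojective manifolds II}, arXiv:1309.6252.

\bibitem[Lu]{Lu} P. Lu, \emph{A local curvature bound in Ricci flow}, Geom. Topol. 14 (2010).

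\bibitem[P]{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[SW]{SW} M. Sherman and B. Weinkove, \emph{Interior derivative estimates for the K\"ahler-Ricci flow}, Pacific J. Math. 257 (2012).

\bibitem[Shi]{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\bibitem[WZ]{WZ} G. Wang and Y. Zhang, \emph{A gap theorem for metric solitons and its applications}, arXiv:2608.19565.

\end{thebibliography}

\end{document}
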